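\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\GL{{\rm GL}}
\def\p{\mathfrak{p}}
\def\calA{\mathcal{A}}
\def\calF{\mathcal{F}}
\def\calG{\mathcal{G}}
\def\calR{\mathcal{R}}
\def\V{\mathcal{V}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Equidistribution of Frobenius classes over a fixed finite field}
\author{Claude}
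\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For a sheaf with large monodromy Deligne \cite{De} proved that the Frobenius classes become equidistributed for Haar measure when the finite field $\F_q$ is enlarged. Katz and Sarnak \cite{KS} deduced that the zeros of many families of $L$-functions obey the laws of random matrices as $q\to\infty$. They conjectured that these laws survive for fixed $q$, where Deligne's theorem no longer gives the distribution of the Frobenius classes.

In this note we find that distribution, for every fixed $q$, for the family of all cuspidal $L$-functions of prime conductor over $\F_q(u)$ with a given number of zeros. It is not Haar measure.

Fix $N\geq1$ and let $\p$ be a prime of $\F_q[u]$ of degree
$$
D=2n+N.
$$
Let $\calF_n(\p)$ be the set of unitary cuspidal automorphic representations $\pi$ of $\GL_n$ over $\F_q(u)$ of conductor exactly $\p$, up to twists by $|\det|^{i\tau}$. Thus $\pi$ is unramified at infinity, and no condition is put on its central character. By Lafforgue \cite{Laf} and Deligne the complete $L$-function of $\pi$ is
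$$
L(s,\pi)=\det\left(1-q^{1/2-s}\,\Theta_\pi\right),\qquad \Theta_\pi\in U(N).
$$
The Frobenius class $\Theta_\pi$ is well defined up to conjugation and scalars.

Put $t:=1/q$ and $(t)_m:=\prod_{i=1}^m(1-t^i)$. Define numbers $\kappa_M$ by
\begin{equation}
\label{kappa}
\sum_{M\geq0}\kappa_M\,(y+y^{-1})^M=\frac1{(t)_\infty^2}\sum_{j\in\Z}t^{j^2/4}\,y^j.
\end{equation}
They are all positive. For example,
$$
\kappa_1=t^{1/4}\prod_{i\geq1}\frac{(1-t^{2i})^3}{(1-t^i)^2}=t^{1/4}(1+2t+2t^2+4t^3+5t^4+\cdots).
$$
Let $\nu_N$ be the probability measure on $U(N)$ whose density with respect to Haar measure is proportional to
$$
\Phi(\Theta):=\exp\left(\sum_{j\geq1}\frac2{q^j+1}\,\frac{|\tr\Theta^j|^2}j\right).
$$

\begin{theorem}
\label{main}
Fix a prime power $q$ and $N\geq1$. Let $\varphi$ be a continuous class function on $U(N)$ that is invariant under scalars. As $n\to\infty$ we have, uniformly in the prime $\p$ of degree $D=2n+N$,
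$$
\#\calF_n(\p)\sim\kappa_N\,q^{D^2/4},\qquad\qquad
\frac1{\#\calF_n(\p)}\sum_{\pi\in\calF_n(\p)}\varphi(\Theta_\pi)\longrightarrow\int_{U(N)}\varphi\,d\nu_N.
$$
\end{theorem}

Every $\pi$ is counted with weight one and there is no restriction on the test function. Note that $\nu_N$ tends to Haar measure as $q\to\infty$. For $n=1$ the family consists of the non-trivial even Dirichlet characters modulo $\p$, whose equidistribution as $q\to\infty$ was proved by Katz \cite{K2}.

We may now let $N$ grow. Let $\Delta(\pi)$ be the Kolmogorov distance between the distribution of the $N$ gaps between consecutive eigenvalues of $\Theta_\pi$, scaled to have mean one, and the GUE spacing distribution. Write $\langle\,\cdot\,\rangle_N$ for the limit as $n\to\infty$ of the average over $\calF_n(\p)$.

\begin{corollary}
\label{large-N}
For every $q$ we have $\langle\Delta\rangle_N\to0$ as $N\to\infty$. For every real $k\geq0$
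$$
\left\langle\frac{\log q}{2\pi}\int_0^{2\pi/\log q}\left|L(\tfrac12+i\tau,\,\cdot\,)\right|^{2k}d\tau\right\rangle_N
\sim\ (t)_\infty^{-2k^2}\,\frac{G(1+k)^2}{G(1+2k)}\,N^{k^2},
$$
where $G$ is the Barnes function.
\end{corollary}

These are the Montgomery--Odlyzko law and the moment asymptotics of the shape predicted in \cite{KeS}, \cite{CFKRS}, with the limit in $n$ replacing the limit in $q$ of \cite{KS}.

\begin{remark}
Results in the literature for fixed $q$ concern particular statistics. Examples are zero densities with restricted Fourier support \cite{Ru} and the moments of quadratic $L$-functions for $q$ large in terms of the order of the moment \cite{BDPW}, \cite{MPPR}. Sawin \cite{Saw} proposed, for a family of characters, a model in which Haar measure is modified by arithmetic data, and $\nu_N$ is in the same spirit. In our family the rank is forced to grow with the conductor. We prove nothing about families of fixed rank, and we give no rate of convergence.
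\end{remark}

The proof uses the Fourier transform to turn $\Theta_\pi$ into part of the \emph{local} parameter of a cusp form on $\GL_D$. Local parameters are expected to follow Plancherel measure, as in Serre's theorem on Hecke eigenvalues \cite{Se}. We show that they do so here, where it is the group rather than the level that grows.

Throughout, $\qb Dm$ is the number of $m$-dimensional subspaces of $\F_q^D$. It lies between $q^{m(D-m)}$ and $q^{m(D-m)}/(t)_\infty$. The letter $C$ and all implied constants may depend on $q$ and on quantities declared fixed, but never on $D$ or $\p$.

\section{Definition of $H_m$}

Let $s$ be a second variable and $K:=\F_q((s))$. Fix a non-trivial additive character $\psi$ of $\F_q$ and a matrix $A\in M_D(\F_q)$ with irreducible characteristic polynomial. The formula
$$
\psi_A(1+\gamma_1s^{-1}+\gamma_2s^{-2}+\cdots):=\psi(\tr A\gamma_1)
$$
defines a character of the first congruence subgroup $U_\infty$ of $\GL_D(\F_q[[s^{-1}]])$. Put $\Gamma:=U_\infty\cap\GL_D(\F_q[s^{-1}])$. Its elements have determinant one.

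Let $X_m$ be the set of pairs $x=(\Lambda,\Lambda')$ of lattices in $K^D$ such that $s\Lambda\subseteq\Lambda'\subseteq\Lambda$ and $W:=\Lambda'/s\Lambda$ has dimension $m$. Thus $X_m=\GL_D(K)/P_m$ for a parahoric subgroup $P_m$. Gluing $\Lambda$ to $\F_q[s^{-1}]^D$ gives a vector bundle $\V$ on $\mathbb P^1$, whose degree we call the degree of $x$. The $\Gamma$-orbits in $X_m$ classify bundles $\V$ with a frame at $\infty$ and a subspace $W$ of the fibre at $0$.

Define $H_m$ as the space of functions $f$ on $X_m$ with
$$
f(\gamma x)=\psi_A(\gamma)f(x)\quad(\gamma\in\Gamma),\qquad\qquad f(sx)=f(x).
$$
It is the sum of the subspaces $H_{m,a}$ of functions supported in degrees congruent to $a$ modulo $D$. We identify $H_{m,a}$ with a space of functions on the points of degree $a$, with squared norm $\sum|f(x)|^2/\#\Gamma_x$, the sum being over $\Gamma$-orbits. (Level structures of this kind are studied geometrically in \cite{BBMY}.)

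We need the following local facts (\cite{He}, \cite[Chapter 6]{BH}). An irreducible representation of $\GL_D(\F_q((s^{-1})))$ that contains the character $\psi_A^{-1}$ of $U_\infty$ is supercuspidal and contains it exactly once. The Langlands parameters of these representations are exactly those induced from a character of the unramified extension $\F_q((s^{-1}))[A]$ that agrees with $\psi_A^{-1}$ on principal units. Equivalently, their restriction to inertia is
\begin{equation}
\label{infinity}
\bigoplus_\alpha\mathcal L_\psi(\alpha s)\otimes(\text{a tame character}),
\end{equation}
where $\alpha$ runs over the eigenvalues of $\pm A$, the sign depending on conventions. We choose $A$ so that the $\alpha$ are the roots of $\p$.

Let $\calA$ be the set of cuspidal automorphic representations $\Pi$ of $\GL_D$ over $\F_q(s)$ that are unramified outside $0$ and $\infty$, such that $\Pi_\infty$ contains $\psi_A^{-1}$ and the scalar $s$ acts trivially on $\Pi_0$. Since $\F_q[s^{-1}]$ is principal, $H_m$ is the space of automorphic forms with this level structure that are fixed by $P_m$. All of them are cuspidal, because $A$ preserves no proper subspace and so $\psi_A$ is non-trivial on the intersection of $U_\infty$ with the unipotent radical of any proper parabolic subgroup. Hence we have an orthogonal decomposition
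\begin{equation}
\label{spectral}
H_m=\bigoplus_{\Pi\in\calA}\Pi_0^{P_m}.
\end{equation}
Each $\Pi_0$ is tempered \cite{Laf}. We say that a representation of $\GL_D(K)$ has \emph{type} $M$ if it is the normalized induction
$$
z_1\times\cdots\times z_M\times\St(w_1)\times\cdots\times\St(w_m),\qquad M+2m=D,\quad |z_i|=|w_i|=1.
$$
Here $z$ stands for the unramified character $s\mapsto z$, and $\St(w)$ for the twist by $w$ of the Steinberg representation of $\GL_2(K)$. Let $\calA_M$ be the set of $\Pi\in\calA$ with $\Pi_0$ of type $M$. The group $\mu_D$ acts on it by twisting with the characters $\zeta^{\deg\det}$.

\begin{proposition}
\label{fourier}
There is a bijection between $\calF_n(\p)$ and $\calA_N/\mu_D$ under which $\Theta_\pi$ has eigenvalues $z_1,\ldots,z_N$.
\end{proposition}

\begin{proof}
By \cite{Laf}, unitary cuspidal representations correspond to irreducible middle extension Weil sheaves of weight zero, compatibly with the local correspondences. Consider such sheaves $\calG$ on $\mathbb A^1$ that are ramified at some finite point. None of their geometric constituents is an Artin--Schreier sheaf $\mathcal L_\psi(bu)$, so the Fourier transform $\calG'$ is an irreducible middle extension of weight one, and $\calG$ is recovered by the inverse transform.

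Write $\calG(\alpha)$ for the local monodromy at $\alpha$ and $\calG_\alpha$ for the stalk. Laumon's stationary phase theorem (\cite[\S\S2.3--2.4]{Lau}, \cite[Chapter 7]{K1}) gives
\begin{align*}
\calG'(\infty)&=\mathrm{FT}_{\infty,\infty}\,\calG(\infty)\ \oplus\ \bigoplus_\alpha\mathcal L_\psi(\alpha s)\otimes\mathrm{FT}_{0,\infty}\left(\calG(\alpha)/\calG_\alpha\right),\\
\calG'(b)/\calG'_b&=\mathrm{FT}_{\infty,0}\left(\calG(\infty)\otimes\mathcal L_\psi(bu)\right).
\end{align*}
The functor $\mathrm{FT}_{\infty,\infty}$ kills slopes $\leq1$ and is an equivalence on slopes $>1$. The functor $\mathrm{FT}_{0,\infty}$ is an equivalence onto slopes $<1$, and it preserves tame characters and unramified representations. Up to sign and twist it is inverted by $\mathrm{FT}_{\infty,0}$, which kills slopes $\geq1$. Therefore the following two conditions are equivalent.
\begin{itemize}
\item[(i)] $\calG$ is lisse outside $\p$, the quotient $\calG(\alpha)/\calG_\alpha$ is a tame character at each root of $\p$, and $\calG(\infty)$ is unramified of rank $n$.
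\item[(ii)] $\calG'$ is lisse outside $0$, has the form \eqref{infinity} at $\infty$, and $\calG'(0)/\calG'_0$ is unramified of rank $n$.
\end{itemize}
Condition (i) says that $\calG$ has rank $n$ and conductor $\p$. The last part of (ii) says that inertia at $0$ is unipotent, with $n$ Jordan blocks of size two and $N$ of size one. So (ii) says that a twist of $\calG'$ comes from $\calA_N$. This gives the bijection.

Finally, $\calG'_0=H^1_c(\mathbb A^1,\calG)$ is an extension of the first cohomology of the middle extension of $\calG$ to $\mathbb P^1$ by its stalk at infinity, which has weight zero. Its Frobenius eigenvalues of weight one are thus those of $q^{1/2}\Theta_\pi$. By local--global compatibility its eigenvalues are the $q^{1/2}z_i$ and the $w_i$.
\end{proof}

Let $H_m^M$ be the part of \eqref{spectral} coming from $\calA_M$. Multiplication by $\zeta^{\deg x}$, for $\zeta\in\mu_D$, permutes the summands by twisting. So $H_m^M$ is the sum of its graded pieces $H^M_{m,a}$.

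\begin{lemma}
\label{period}
Let $M\geq1$ and let $T$ be a Hecke operator on $X_m$ that preserves degrees. Then $\tr(T\mid H^M_{m,a})$ is periodic in $a$ with period $M$, and its mean is $D^{-1}\sum_{\Pi\in\calA_M}\tr(T\mid\Pi_0^{P_m})$.
\end{lemma}

\begin{proof}
The trace equals $D^{-1}\sum_{\zeta\in\mu_D}\zeta^{-a}\tr(\zeta^{\deg}\,T\mid H_m^M)$. Only those $\zeta$ that fix some $\Pi\in\calA_M$ contribute. Such a $\zeta$ permutes $z_1,\ldots,z_M$, so $\zeta^M=1$.
\end{proof}

\section{The dimension of $H_m$}

We treat the identity operator first, since the bounds for it control the error terms for all other operators. Call a $\Gamma$-orbit \emph{relevant} if $\psi_A$ is trivial on its stabilizers. The relevant orbits of degree $a$ index an orthogonal basis of $H_{m,a}$. For fixed $a\geq0$ put
$$
\V_b:=\mathcal O(1)^{a+b}\oplus\mathcal O^{D-a-2b}\oplus\mathcal O(-1)^b,\qquad b\geq0.
$$
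We will repeatedly use the following remark. If $h\neq0$ is an endomorphism of $\F_q^D$ of bounded rank and $W$ is a uniformly random subspace of dimension $n\leq D/2$, then
\begin{equation}
\label{invariant}
\Prob(hW\subseteq W)\ll q^{-n}.
\end{equation}
Indeed, such a $W$ either lies in the kernel of $h$ or contains a non-zero vector of its image.

\begin{proposition}
\label{dimension}
{\rm(i)} There is a constant $C$, depending only on $q$, such that $\dim H_{m,a}\leq C^{a+M}\qb Dm$ whenever $a\geq0$ and $M=D-2m\geq1$.

{\rm(ii)} Fix $N\geq1$, $a\geq0$ and $\varepsilon>0$. There is a $B$ such that, for large $D$, at most $\varepsilon\qb Dn$ relevant orbits of degree $a$ in $X_n$ have a bundle other than $\V_0,\ldots,\V_B$.
\end{proposition}

\begin{proof}
Let $\V=\bigoplus_i\mathcal O(i)^{d_i}$ have degree $a$. Let $\mathfrak s_j(W)$ be the space of $h\in H^0(\End\V(-j\infty))$ whose value $h_0$ at $0$ preserves $W$. The stabilizer of $x$ is $1+\mathfrak s_1(W)$. The linear map $h\mapsto\gamma_1$ has kernel $\mathfrak s_2(W)$. Its image $\mathfrak n$ consists of strictly upper triangular matrices, in a basis adapted to the splitting. The orbit with frame $g\in\GL_D(\F_q)$ is relevant exactly when $g^{-1}Ag\in\mathfrak n^\perp$.

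Suppose that the set $\{i:d_i\neq0\}$ has a gap. The maps across the gap that vanish at $0$ and $\infty$ then show that $\mathfrak n$ contains the nilradical of a proper parabolic subalgebra, and no orbit is relevant. So we may assume that this set is an interval.

At most one matrix with given first $D-1$ columns is conjugate to $A$. For if $Y$ and $Y+v\,{}^te_D$ have the same characteristic polynomial, then ${}^te_DY^iv=0$ for all $i$, and irreducibility forces $v=0$. Now $\mathfrak n^\perp$ contains all matrices supported on the last column, and the centralizer of $A$ has order $q^D-1$. Hence at most $\#\mathfrak n^\perp=q^{D^2}\#\mathfrak s_2(W)/\#\mathfrak s_1(W)$ frames are relevant. By Riemann--Roch and Serre duality
\begin{equation}
\label{aut}
\#\Aut\V=q^{D^2+h^0(\End\V(-2))}\prod_i(t)_{d_i}.
\end{equation}
The number of relevant orbits with bundle $\V$ is therefore at most
\begin{equation}
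\label{relevant}
\frac{q^{D^2}}{\#\Aut\V}\sum_W\#\mathfrak s_2(W)=\qb Dm\,\frac{\Prob(h_0W\subseteq W)}{\prod_i(t)_{d_i}},
\end{equation}
where $W$ and $h\in H^0(\End\V(-2\infty))$ are independent and uniform.

There are at most $2^D$ bundles to consider. Bounding the probability by one proves (i) when $m\leq D/3$, as then $D\leq3M$. Assume from now on that $D/3<m<D/2$.

Let $\V_+$ and $\V_-$ be the sums of the summands of positive and of negative degree, and let $b_\pm$ be their ranks. In the fibre at $0$, let $r_+$ be the dimension of the image of $\V_+$ modulo $W$, and $r_-$ that of the projection of $W$ to $\V_-$. For given $W$ the condition $h_0W\subseteq W$ is linear in $h$. It has rank at least $r_+r_-$, as we see by taking $h$ in $\Hom(\V_-,\V_+(-2\infty))$.

A random $b\times c$ matrix has rank at most $r$ with probability $\ll q^{-(b-r)(c-r)}$. Since $m$ and $D-m$ exceed $D/3$, it follows that $\Prob(r_\pm\leq b_\pm/4)\ll q^{-b_\pm D/16}$. Thus
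$$
\Prob(h_0W\subseteq W)\ll q^{-b_+b_-/16}.
$$
At most $2^{b_++b_-}$ of our bundles have given $b_\pm$, so together they contribute
\begin{equation}
\label{tail}
\ll C^{b_++b_-}q^{-b_+b_-/16}\qb Dm.
\end{equation}
For a suitable constant $B_0$ this is at most $2^{-b_+-b_-}\qb Dm$ when both $b_\pm\geq B_0$. Since the degree is $a$ and there is no gap, we also have $b_+\leq a+b_-^2$ and $b_-\leq b_+^2$. The remaining pairs therefore satisfy $b_++b_-\leq a+2B_0^2$. Summing \eqref{tail} proves (i).

The same sum shows that in (ii) we may assume $b_++b_-$ bounded. This leaves a bounded number of bundles. If one of them has a summand $\mathcal O(i)$ with $|i|\geq2$, then $h_0$ is uniform in a space of dimension at least $d_0$ whose elements have bounded rank. By \eqref{invariant} the probability in \eqref{relevant} is then $\ll q^{-d_0}+q^{-n}$, which tends to zero. The other bundles are the $\V_b$.
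\end{proof}

\section{General Hecke operators}

\subsection{Drinfeld's generators}

The centre of the Hecke algebra sees the $z_i$ and the $w_i$ only together. We need operators that see the $z_i$ alone.

Define operators $E_0,E_1,F_0,F_1$ on functions on $\bigsqcup_mX_m$ as follows. The value of $E_0f$ at $(\Lambda,\Lambda')$ is the sum of $f$ over the points obtained by enlarging $\Lambda$ by length one. These points form a projective space, and we multiply the sum by $q^{-d/2}$, where $d$ is its dimension. For $F_0$ we shrink $\Lambda$ instead, and $E_1,F_1$ do the same to $\Lambda'$. These operators act on $S(\sigma):=\bigoplus_m\sigma^{P_m}$ for every smooth representation $\sigma$ of $\GL_D(K)$. We use three known facts.

\begin{itemize}
\item[(a)] The $E_i,F_i$ are the Chevalley generators for an action of the quantum loop algebra of $\mathfrak{sl}_2$ with parameter $q^{1/2}$. The summand $\sigma^{P_m}$ has weight $D-2m$ (\cite{GV}, \cite{Lu}).
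\item[(b)] The functor $S$ is affine Schur--Weyl duality applied to Iwahori invariants. It takes parabolic induction to tensor product (\cite{CP}, \cite{VV}). It takes the character $z$ to the two-dimensional evaluation module with parameter $z$, and $\St(w)$ to the trivial module. It kills all other discrete series. So for irreducible tempered $\sigma$ we have $S(\sigma)=0$ unless $\sigma$ has some type $M$, and then $S(\sigma)$ is a tensor product of $M$ evaluation modules.
\item[(c)] Suitable multiples $Z_j$, $j\neq0$, of Drinfeld's generators $h_j$ commute and have loop degree $\pm j$. Their joint generalized eigenvalues on the weight $M-2r$ subspace of this tensor product are \cite{FR}
\begin{equation}
\label{eigen}
\sum_{i\notin I}z_i^j-q^{\pm j}\sum_{i\in I}z_i^j,\qquad I\subseteq\{1,\ldots,M\},\quad\#I=r.
\end{equation}
\end{itemize}
The signs, and a common rescaling of the $z_i$, depend on conventions and play no role below.

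\begin{remark}
By Proposition~\ref{fourier}, the $L$-function of $\pi$ is essentially the Drinfeld polynomial of $S(\Pi_0)$. A relation of this kind between $L$-functions and quantum loop algebras goes back to Kapranov \cite{Kap}.
\end{remark}

Let $p_j$, $j\neq0$, be indeterminates. Let $\calR_l$ be the span of the monomials $p_{j_1}p_{j_2}\cdots$ with $\sum j_i=0$ and $\sum|j_i|\leq l$. We give this finite-dimensional space the $\ell^1$ norm of the coefficients. Setting $p_j=\sum_iz_i^j$ makes $\varphi\in\calR_l$ a class function on each $U(M)$. Let $R_r\varphi(z_1,\ldots,z_M)$ be the sum over $I$ of the values of $\varphi$ at \eqref{eigen}. In particular $R_0\varphi=\varphi$.

Fix $N$ and $\varphi$, and let $T$ be the operator on $X_n$ obtained by substituting $Z_j$ for $p_j$ in $\varphi$. It is a linear combination, independent of $D$, of words in which $E_i$ and $F_i$ occur equally often. So its kernel $T(x,y)$ is $\GL_D(K)$-invariant. It vanishes unless $x$ and $y$ have the same degree and $\dim\Lambda_x/(\Lambda_x\cap\Lambda_y)\leq C$.

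\begin{lemma}
\label{operator}
If $\sigma$ has type $M=N+2r$, then $\sigma^{P_n}$ has dimension $\binom Mr$. On this space $T$ has trace $R_r\varphi(z)$ and norm at most $C^M$.
\end{lemma}

\begin{proof}
Only the norm needs an argument. Give $S(\sigma)$ the squared norm $\sum_m\qb Dm\|v_m\|^2$. The unnormalized sums defining $E_i$ and $F_i$ are then adjoint. So on each weight space $E_i^*=q^cF_i$ with $|c|\leq M$. All weights are at most $M$, so by the representation theory of quantum $\mathfrak{sl}_2$ the eigenvalues of $F_iE_i$ are at most $C^M$. Hence each generator has norm at most $C^M$.
\end{proof}

\subsection{Plancherel measure}

Let $\mu$ be the Plancherel measure of $\GL_D(K)$, the maximal compact subgroup having volume one. For any Hecke operator $T'$ on $X_m$
\begin{equation}
\label{plancherel}
\qb Dm\,T'(x,x)=\int\tr(T'\mid\sigma^{P_m})\,d\mu(\sigma).
\end{equation}
For $M\geq1$ define two measures on the conjugacy classes of $U(M)$ by
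$$
\alpha_M(f):=\frac{q^{-D^2/4}}D\sum_{\Pi\in\calA_M}f(z),\qquad\qquad
\beta_M(f):=\frac{q^{-D^2/4}}{(t)_\infty}\int_{\text{type }M}f(z)\,d\mu.
$$
If $\sigma$ has type $M=D-2m$, then $\sigma^{P_m}$ is a line. Apply Lemma~\ref{period} and \eqref{plancherel} to the identity operator on $X_m$, and use Proposition~\ref{dimension}(i) for $0\leq a<M$. This gives
\begin{equation}
\label{mass}
\alpha_M(1),\ \beta_M(1)\leq C^Mt^{M^2/4},
\end{equation}
with $C$ depending only on $q$. By Lemmas~\ref{period} and~\ref{operator} it follows that, for every $a$,
\begin{equation}
\label{old}
\dim H^M_{n,a}\leq M\,2^M\alpha_M(1)\,q^{D^2/4}\leq C^Mt^{M^2/4}q^{D^2/4}.
\end{equation}
We now sum the norm bound of Lemma~\ref{operator} over $M$, once against \eqref{old} and once against \eqref{plancherel} for $T'=TT^*$. We obtain
\begin{equation}
\label{HS}
\tr(TT^*\mid H_{n,a})\ll\qb Dn,\qquad\qquad\sum_y|T(x,y)|^2\ll1.
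\end{equation}

\begin{lemma}
\label{limit}
As $n\to\infty$ the probability measure $\beta_N/\beta_N(1)$ converges to $\nu_N$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{AP} the density of $\mu$ on the torus of parameters of type $N$ is a constant times
$$
\prod_{i\neq j}\frac{1-z_i/z_j}{1-tz_i/z_j}\ \cdot\ \prod_{i\neq j}\frac{1-w_i/w_j}{1-t^2w_i/w_j}\ \cdot\ \prod_{i,j}\left|\frac{1-t^{1/2}w_j/z_i}{1-t^{3/2}w_j/z_i}\right|^2.
$$
The first factor is a constant multiple of Weyl's density times $\exp\sum_jt^j|p_j(z)|^2/j$. The third is $|g(w)|^2$, where
$$
g(w):=\exp\sum_{j\geq1}\frac{\eta_j\,p_j(w)}j,\qquad\eta_j:=-t^{j/2}(1-t^j)\,\overline{p_j(z)}.
$$
Normalize the second factor to be a probability density. The Hall--Littlewood polynomials $P_\lambda(w;t^2)$ are orthogonal for it, with squared norms
$$
\frac1{b_\lambda(t^2)}\prod_{i=0}^{l(\lambda)-1}\left(1-t^{2(n-i)}\right)
$$
in the notation of \cite[Chapters III and VI.9]{Mac}. These increase with $n$ to $1/b_\lambda(t^2)$. That is the squared norm of $P_\lambda$ for the scalar product in which the $p_\lambda$ are orthogonal with squared norms $z_\lambda\prod_i(1-t^{2\lambda_i})^{-1}$. Hence the mean of $|g|^2$ increases to
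$$
\exp\sum_{j\geq1}\frac{|\eta_j|^2}{j(1-t^{2j})}.
$$
The lemma follows by monotone convergence, since
$$
t^j+\frac{t^j(1-t^j)^2}{1-t^{2j}}=\frac2{q^j+1}.\qedhere
$$
\end{proof}

\subsection{The trace formula}

\begin{proposition}
\label{trace}
Fix $N$, $\varphi$ and $a\geq0$. As $n\to\infty$
$$
\tr(T\mid H_{n,a})=\qb Dn\left(\frac{T(x,x)}{(t)_\infty}+o(1)\right).
$$
\end{proposition}

We need three estimates. Fix $b$ and a lattice $\Lambda$ with bundle $\V_b$, and let $x_W\in X_n$ be the point given by $W\subseteq\Lambda/s\Lambda$. Put $\delta(\gamma):=\dim\Lambda/(\Lambda\cap\gamma\Lambda)$. Let $\overline\psi(Y)$ be the average of $\psi(\tr A'Y)$ over the conjugates $A'$ of $A$.

\begin{lemma}
\label{character}
If $Y$ has fixed rank $r$, then $|\overline\psi(Y)|\ll q^{-rD}$.
\end{lemma}

\begin{proof}
We use induction on $r$, and may assume $r\geq1$ and $D\geq2r$. Let $V$ be the image of $Y$. No conjugate of $A$ preserves $V$. So the sum of $\overline\psi$ over all maps $\F_q^D\to V$ that agree with $Y$ on $V$ is zero.

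The surjective maps among these number $\gg q^{rD}$. Each has the form $Yg$ for an automorphism $g$ that is the identity on $V$, and so equals $g^{-1}Yg$. The maps of rank $j<r$ number $\ll q^{jD}$ and by induction contribute $O(1)$.
\end{proof}

\begin{lemma}
\label{count}
For fixed $\delta\geq0$, the sum of $|\overline\psi(\gamma_1)|$ over the $\gamma\in\Gamma$ with $\delta(\gamma)=\delta$ is $\ll q^{\delta D}$. For these $\gamma$ the rank of $\gamma-1$ is bounded.
\end{lemma}

\begin{proof}
View $h:=\gamma-1$ as a rational endomorphism of $\V_b$. Let $\rho$ be its rank and let $r\leq\rho$ be the rank of $\gamma_1$. Let $\mathcal I\subseteq\V_b$ be its saturated image and $\mathcal Q:=\V_b/\ker h$. The determinant of the induced rational map from $\mathcal Q$ to $\mathcal I$ has a pole of order at most $\delta$ at $0$ and no other pole. It vanishes to order at least $2\rho-r$ at $\infty$. Hence
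$$
2\rho+\deg\mathcal Q-\deg\mathcal I\leq\delta+r.
$$
Since $\deg\mathcal I\leq a+b$ and $\deg\mathcal Q\geq-b$, the numbers $\rho$, $\deg\mathcal I$ and $\deg\mathcal Q$ are bounded.

The line summands of $\mathcal I$ have degree at most $1$, and those of $\mathcal Q$ have degree at least $-1$. So there are boundedly many choices for the isomorphism classes of $\mathcal I$ and $\mathcal Q$ and for the map between them. For the same reason
$$
\#\Hom(\mathcal I,\V_b)\ll q^{(\rho-\deg\mathcal I)D},\qquad\#\Hom(\V_b,\mathcal Q)\ll q^{(\rho+\deg\mathcal Q)D}.
$$
Thus there are $\ll q^{(\delta+r)D}$ elements $\gamma$ with given $r$. Now apply Lemma~\ref{character}.
\end{proof}

\begin{lemma}
\label{average}
Let $\gamma\in\Gamma$ with $\delta(\gamma)=\delta$ fixed. If $\delta=0$, assume that $\gamma$ acts non-trivially on $\Lambda/s\Lambda$. Then the average over $W$ satisfies
$$
\E_W\,|T(x_W,\gamma x_W)|\ll q^{-\delta D-n/2}.
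$$
\end{lemma}

\begin{proof}
Let $P_x$ be the stabilizer of $x$ in $\GL_D(K)$. By invariance and \eqref{HS} we have $|T(x,y)|\ll(\#P_xy)^{-1/2}$.

Suppose $\delta=0$. By \eqref{invariant} we have $\gamma W\neq W$ except with probability $\ll q^{-n}$. If $W\cap\gamma W$ has codimension $j\geq1$ in $W$, then the orbit of $\gamma W$ under the stabilizer of $W$ has $q^{j^2}\qb nj\qb{D-n}j\geq q^{D-1}$ elements. The claim follows.

Suppose $\delta\geq1$. Choose a basis $e_i$ of $\Lambda$ such that the $s^{\lambda_i}e_i$ form a basis of $\gamma\Lambda$. Then $\sum\lambda_i=0$ and $\sum|\lambda_i|=2\delta$. Let $G_\Lambda$ be the stabilizer of $\Lambda$ and $J:=G_\Lambda\cap G_{\gamma\Lambda}$. We have
$$
[G_\Lambda:J]\geq q^{\sum_{i<j}|\lambda_i-\lambda_j|}\gg q^{2\delta D}.
$$
The group $J$ acts on $\Lambda/s\Lambda$ through a parabolic subgroup with one block of size at least $D-2\delta$. It therefore has $O(1)$ orbits on the set of $W$.

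The elements of $J$ that act trivially on $\Lambda/s\Lambda$ fix every $x_W$. Their image in $\GL(\gamma\Lambda/s\gamma\Lambda)$ contains the unipotent radical $U$ generated by the root groups with $\lambda_i>\lambda_j$. Moving first $\gamma\Lambda$ and then the second lattice, we find
$$
\#(P_{x_W}\gamma x_W)\geq[G_\Lambda:J]\cdot\frac{\#(JW)}{\qb Dn}\cdot\#(U\gamma W).
$$
The mean over $W$ of $\qb Dn/\#(JW)$ is the number of orbits of $J$, which is $O(1)$. The subspace $\gamma W$ of $\gamma\Lambda/s\gamma\Lambda$ is uniformly distributed. So by Burnside's lemma the mean of $1/\#(U\gamma W)$ is the probability that a random element of $U$ fixes a random subspace. This is $\ll q^{-n}$ by \eqref{invariant}, because $\#U\geq q^{D-1}$ and $g-1$ has bounded rank for $g\in U$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{trace}]
Compute the trace in the orthogonal basis of relevant orbits, and choose $B$ as in Proposition~\ref{dimension}(ii). By Cauchy--Schwarz and \eqref{HS}, the orbits with a bundle other than $\V_0,\ldots,\V_B$ contribute $\ll\varepsilon^{1/2}\qb Dn$.

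The orbit of $x$ contributes $(\#\Gamma_x)^{-1}\sum_\gamma T(x,\gamma x)\psi_A(\gamma)$, and this expression is zero for an orbit that is not relevant. Summing over frames, the bundle $\V_b$ contributes
$$
\frac{\#\GL_D(\F_q)}{\#\Aut\V_b}\,\qb Dn\sum_{\gamma\in\Gamma}\overline\psi(\gamma_1)\,\E_W\,T(x_W,\gamma x_W).
$$
Only bounded values of $\delta(\gamma)$ occur. By Lemma~\ref{count}, the terms covered by Lemma~\ref{average} add $O(q^{-n/2})$ to the sum over $\gamma$. The other terms have $\gamma-1\in H^0(\End\V_b(-0-\infty))$. This space has dimension $b(a+b)$ and $\gamma\mapsto\gamma_1$ is injective on it. By Lemma~\ref{character} its non-zero elements add $O(q^{-D})$. So the sum over $\gamma$ is $T(x,x)+o(1)$.

By \eqref{aut} the factor in front tends to $t^{b(a+b)}/\left((t)_b(t)_{a+b}\right)$. The Durfee rectangle identity gives
$$
\sum_{b\geq0}\frac{t^{b(a+b)}}{(t)_b(t)_{a+b}}=\frac1{(t)_\infty}.
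$$
Since $T(x,x)$ is bounded, we conclude by letting $\varepsilon\to0$ and $B\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Average Proposition~\ref{trace} over $0\leq a<N(N+2)\cdots(N+2r_0)$ and divide by $q^{D^2/4}$. By \eqref{plancherel} the right hand side becomes $\sum_r\beta_{N+2r}(R_r\varphi)+o(1)$. On the left, by Lemma~\ref{period}, type $N+2r$ contributes exactly $\alpha_{N+2r}(R_r\varphi)$ if $r\leq r_0$. By \eqref{old} and Lemma~\ref{operator} the contribution of all larger $r$ tends to zero as $r_0\to\infty$, uniformly in $D$. Hence, for every $N\geq1$ and $\varphi\in\calR_l$,
\begin{equation}
\label{system}
\sum_{r\geq0}(\alpha_{N+2r}-\beta_{N+2r})(R_r\varphi)\longrightarrow0.
\end{equation}

We must isolate the term $r=0$. On $U(M)$ the function $R_r\varphi$ is given by an element of $\calR_l$ of norm at most $CM^{r+l}\|\varphi\|$, where $C$ depends only on $q$ and $l$. To see this, expand a product of sums \eqref{eigen} and group the terms according to which indices coincide. After summing over $I$, each augmented monomial symmetric function has coefficient $O(\binom Mr)$. These functions are fixed polynomials in the $p_j$ and $p_0=M$.

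Let $\varepsilon_N$ be the upper limit, as $D\to\infty$ with $D\equiv N\bmod2$, of the maximum over $A$ of the norm of $\alpha_N-\beta_N$ on $\calR_l$. From \eqref{mass} and \eqref{system} we get
\begin{equation}
\label{recursion}
\varepsilon_N\leq C^Nt^{N^2/4},\qquad\qquad\varepsilon_N\leq C\sum_{r\geq1}(N+2r)^{r+l}\,\varepsilon_{N+2r},
\end{equation}
with $C$ independent of $N$. These inequalities force $\varepsilon_N=0$. Indeed, $\Sigma:=\sup_{N\geq N_0}(N!)^{l+2}\varepsilon_N$ is finite by the first one. Since $(N+2r)!/N!\geq(N+2r)^r$, the second gives $\Sigma\leq C\,\Sigma\sum_{r\geq1}N_0^{-r}$. So $\Sigma=0$ for $N_0$ large, and descending induction treats $N<N_0$. We have proved that
\begin{equation}
\label{compare}
\alpha_N(\varphi)-\beta_N(\varphi)\longrightarrow0.
\end{equation}

Next we find the total mass. Formula \eqref{plancherel} for the identity operator and the coefficient of $y^N$ in \eqref{kappa} give
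$$
\sum_{r\geq0}\binom{N+2r}r\beta_{N+2r}(1)=\frac{q^{-D^2/4}}{(t)_\infty}\qb Dn\longrightarrow\frac{t^{N^2/4}}{(t)_\infty^2}=\sum_{r\geq0}\binom{N+2r}r\kappa_{N+2r}.
$$
Put $Y=y+y^{-1}$. By Jacobi's triple product, the even and odd parts of $\sum_jt^{j^2/4}y^j$ are
$$
\prod_{i\geq1}(1-t^{2i})\left((1-t^{2i-1})^2+t^{2i-1}Y^2\right),\qquad
t^{1/4}\,Y\prod_{i\geq1}(1-t^{2i})\left((1-t^{2i})^2+t^{2i}Y^2\right).
$$
Thus $0<\kappa_M\ll t^{M^2/4}$. The upper limits of $|\beta_N(1)-\kappa_N|$ therefore satisfy \eqref{recursion} with $l=0$, and so $\beta_N(1)\to\kappa_N$.

Combining this with \eqref{compare} and Lemma~\ref{limit}, we obtain $\alpha_N(\varphi)\to\kappa_N\int\varphi\,d\nu_N$ for $\varphi$ in any $\calR_l$. By the Stone--Weierstrass theorem this extends to all $\varphi$ as in Theorem~\ref{main}. By Proposition~\ref{fourier}
$$
\alpha_N(\varphi)=q^{-D^2/4}\sum_{\pi\in\calF_n(\p)}\frac{\varphi(\Theta_\pi)}{\omega(\pi)},
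$$
where $\omega(\pi)$ is the order of the stabilizer in $\mu_D$ of a corresponding $\Pi$. As in Lemma~\ref{period}, this order divides $N$, and if it exceeds one then $\tr\Theta_\pi=0$. The closed set $\{\tr\Theta=0\}$ has $\nu_N$-measure zero. Hence only $o(q^{D^2/4})$ of the $\pi$ have $\omega(\pi)>1$, and the weights may be dropped. \qed

\subsection{Proof of Corollary~\ref{large-N}}

By Theorem~\ref{main} both claims are statements about $\nu_N$. For an exponentially decreasing sequence $\eta=(\eta_j)$ put $e_\eta(\Theta):=\exp(2\re\sum_j\eta_j\tr\Theta^j)$. Put $g_k:=G(1+k)^2/G(1+2k)$. We use Szeg\H o's inequality \cite[Chapter 6]{Si} and Widom's theorem \cite{Wi}, which state that for Haar measure
$$
\int e_\eta\leq\exp\sum_jj|\eta_j|^2,\qquad
\int|\det(1-\Theta)|^{2k}e_\eta\sim g_kN^{k^2}\exp\sum_j\left(j|\eta_j|^2-2k\re\eta_j\right).
$$
Let $c_j:=2/(q^j+1)\leq2/3$ and let $\xi_j$ be independent standard complex Gaussian variables. Then $\Phi^p=\E\,e_\eta$ for $\eta_j=(pc_j/j)^{1/2}\xi_j$.

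Taking $p=4/3$ we get $\int\Phi^{4/3}\leq\prod_j(1-4c_j/3)^{-1}$, a finite bound independent of $N$. We have $\Phi\geq1$ and $0\leq\Delta\leq1$. Also $\int\Delta\to0$ for Haar measure by \cite[Chapter 1]{KS}. H\"older's inequality gives the first claim.

Now take $p=1$ and $\theta=1-1/N$, with $N\geq2$. On the unit circle $|1-z|^2\leq\theta^{-1}|1-\theta z|^2$. Szeg\H o's inequality for the sequence $\eta_j-k\theta^j/j$ then gives
$$
N^{-k^2}\int|\det(1-\Theta)|^{2k}e_\eta\leq4^k\exp\sum_j\left(j|\eta_j|^2+2k|\eta_j|\right).
$$
The right hand side has finite expectation. By dominated convergence we may take expectations in Widom's theorem, which yields
$$
\int|\det(1-\Theta)|^{2k}\,\Phi\sim g_kN^{k^2}\prod_{j\geq1}\frac1{1-c_j}\exp\frac{k^2c_j}{j(1-c_j)}.
$$
Divide by the case $k=0$. The second claim follows from
$$
\sum_{j\geq1}\frac{c_j}{j(1-c_j)}=\sum_{j\geq1}\frac2{j(q^j-1)}=-2\log(t)_\infty.\eqno\qed
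$$

\begin{thebibliography}{99}
\small
\bibitem{AP} A.-M. Aubert and R. Plymen, Plancherel measure for $\GL(n,F)$ and $\GL(m,D)$: explicit formulas and Bernstein decomposition, J. Number Theory 112 (2005); arXiv:math/0302169.
\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions, arXiv:2302.07664.
\bibitem{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen and Z. Yun, Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers, arXiv preprint (2022).
\bibitem{BH} C. Bushnell and G. Henniart, To an effective local Langlands correspondence, Mem. Amer. Math. Soc. 231 (2014).
\bibitem{CP} V. Chari and A. Pressley, Quantum affine algebras and affine Hecke algebras, Pacific J. Math. 174 (1996).
\bibitem{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, Integral moments of $L$-functions, Proc. London Math. Soc. 91 (2005).
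\bibitem{De} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980).
\bibitem{FR} E. Frenkel and N. Reshetikhin, The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal W$-algebras, Contemp. Math. 248 (1999).
\bibitem{GV} V. Ginzburg and E. Vasserot, Langlands reciprocity for affine quantum groups of type $A_n$, Int. Math. Res. Not. (1993).
\bibitem{He} G. Henniart, Correspondance de Langlands--Kazhdan explicite dans le cas non ramifi\'e, Math. Nachr. 158 (1992).
\bibitem{Kap} M. Kapranov, Eisenstein series and quantum affine algebras, J. Math. Sci. 84 (1997).
\bibitem{K1} N. Katz, Exponential sums and differential equations, Ann. of Math. Studies 124, 1990.
\bibitem{K2} N. Katz, On a question of Keating and Rudnick about primitive Dirichlet characters with squarefree conductor, Int. Math. Res. Not. (2013).
\bibitem{KS} N. Katz and P. Sarnak, Random matrices, Frobenius eigenvalues, and monodromy, AMS Colloq. Publ. 45, 1999.
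\bibitem{KeS} J. Keating and N. Snaith, Random matrix theory and $\zeta(1/2+it)$, Comm. Math. Phys. 214 (2000).
\bibitem{Laf} L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. 147 (2002).
\bibitem{Lau} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, Publ. Math. IH\'ES 65 (1987).
\bibitem{Lu} G. Lusztig, Aperiodicity in quantum affine $\mathfrak{gl}_n$, Asian J. Math. 3 (1999).
\bibitem{Mac} I. G. Macdonald, Symmetric functions and Hall polynomials, second edition, Oxford, 1995.
\bibitem{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, Uniform twisted homological stability, arXiv:2402.00354.
\bibitem{Ru} Z. Rudnick, Traces of high powers of the Frobenius class in the hyperelliptic ensemble, Acta Arith. 143 (2010).
\bibitem{Saw} W. Sawin, A refined random matrix model for function field $L$-functions, arXiv preprint (2024).
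\bibitem{Se} J.-P. Serre, R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$, J. Amer. Math. Soc. 10 (1997).
\bibitem{Si} B. Simon, Orthogonal polynomials on the unit circle, Part 1, AMS Colloq. Publ. 54, 2005.
\bibitem{VV} M. Varagnolo and E. Vasserot, On the decomposition matrices of the quantized Schur algebra, Duke Math. J. 100 (1999).
\bibitem{Wi} H. Widom, Toeplitz determinants with singular generating functions, Amer. J. Math. 95 (1973).
\end{thebibliography}

\end{document}
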